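\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{proposition}{\sc Proposition}
\newtheorem*{lemma}{\sc Lemma}
\newtheorem*{corollary}{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\it Remark}
\newtheorem{example}{\it Example}
\newtheorem{definition}{\sc Definition}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\PM}{\mathbb{P}}
\newcommand{\OM}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The normal Lagrangian surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the normal Lagrangian surface germs in a complex symplectic fourfold. Up to symplectomorphism, the only singular one is the cone over the twisted cubic. This answers a question of van Straten on rational triple points. It follows that, in any dimension, this cone is the only singularity in codimension two of a Lagrangian variety with rational singularities. If the variety is also Gorenstein, it is smooth in codimension three.
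\end{abstract}
\maketitle

\section*{Introduction}
Singular Lagrangian varieties occur as characteristic varieties, as fibres of integrable systems and as spectra of Frobenius manifolds (\cite{Gi,Hert,SvS1}). The familiar examples are almost never normal.

Let $\omega$ be a holomorphic symplectic form on $(\CM^{2n},0)$. A reduced germ $L\subset(\CM^{2n},0)$ of pure dimension $n$ is \emph{Lagrangian} if $\omega$ vanishes on its smooth part. Normal curves are smooth, so the first case in which one can look for normal Lagrangian singularities is $n=2$.

The cone $C\subset\CM^4$ over the twisted cubic provides one. It is the image of the map
$$(s,t)\mapsto(x_1,x_2,x_3,x_4)=(s^3,s^2t,st^2,t^3),$$
and it is Lagrangian for the form
$$\omega_C=dx_1\wedge dx_4-3\,dx_2\wedge dx_3 .$$
This cone is the simplest rational triple point. There are infinitely many others, and all of them embed in $\CM^4$. In his list of problems \cite{vS}, van Straten asked whether they can all be realised as Lagrangian singularities. More generally, Hwang proved that normal Legendrian singularities are rigid, and suggested that they might be classified (\cite{Hw}).

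Two special cases are known. Hertling asked whether there is an isolated Gorenstein Lagrangian surface singularity (\cite{Hert}). Sevenheck and van Straten reduced this question to the Zariski--Lipman conjecture and excluded the quasi-homogeneous ones (\cite{SvS2}). The others are excluded by \cite{Ka}, or by the results on torsion differentials in \cite{Zh,Hw}. For homogeneous cones, Lvovski proved that a smooth linearly normal Legendrian curve in $\PM^3$ is a line or a twisted cubic (\cite{Lv}; see also \cite{Bu,LM}).

We make no assumption of homogeneity and prove that
\begin{enumerate}
\item a normal Lagrangian surface germ is either smooth or symplectomorphic to $C$,
\item a Lagrangian variety of any dimension with rational singularities is, outside a subset of codimension three, locally either smooth or the product of $C$ with a smooth germ,
\item the singular locus of a Lagrangian variety with rational Gorenstein singularities has codimension at least four.
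\end{enumerate}
Both bounds on the codimension are attained. In particular, no rational triple point other than $C$ is Lagrangian, even after multiplication by a smooth factor.

All spaces are complex analytic, and $\m$ denotes the maximal ideal of the local ring under consideration.

\section{Integral dependence on a normal singularity}

\subsection{The square of the maximal ideal}
Let $J$ be an ideal of an analytic or complete local domain $R$. An element $g\in R$ is \emph{integral} over $J$ if it satisfies an equation $g^k+a_1g^{k-1}+\dots+a_k=0$ with $a_i\in J^i$. We use three standard facts (see e.g.\ \cite{LT}):
\begin{enumerate}
\item if $g\kk\subset J\kk$ for some non-zero ideal $\kk$, then $g$ is integral over $J$,
\item if $g$ is a section of $J\OM_{\tilde X}$ on a resolution $\tilde X$ of an analytic germ, then $g$ is integral over $J$,
\item if $g$ is integral over $J$, then $\ord g\geq\ord J$ along every arc $R\to\CM[[t]]$.
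\end{enumerate}

\begin{proposition}
\label{P::square}
Let $X$ be a rational surface singularity, or an isolated rational Gorenstein threefold singularity which is not a complete intersection. Then the ideal $\m^2\subset\OM_{X,0}$ is integrally closed.
\end{proposition}
\begin{proof}
On a rational surface singularity, every product of integrally closed ideals is integrally closed (\cite{Li}, Theorem 7.1).

In the second case, a general hyperplane section $H=\{\ell=0\}$ through the singular point is a rational double point or a minimally elliptic singularity (\cite{Re}, Theorem 2.6). It is not a complete intersection, because $X$ is not. By Laufer's theorem (\cite{La}, Theorem 3.13), its fundamental cycle $Z$ satisfies $Z^2\leq-3$, and the square of its maximal ideal is $H^0(\OM(-2Z))$. This ideal is integrally closed. Thus, if $g\in\OM_{X,0}$ is integral over $\m^2$, its class in $\m/\m^2$ is proportional to $\ell$. Taking two independent general forms $\ell$, we get $g\in\m^2$.
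\end{proof}

\subsection{Conormal forms}
Let $X\subset(\CM^m,0)$ be a normal germ. Write $P=\OM_{\CM^m,0}$, let $I\subset P$ be the ideal of $X$, and put $R=P/I$.

\begin{definition}
A one-form is \emph{conormal} to $X$ if its pull-back to the smooth part of $X$ is zero. We denote by $\mathcal C\subset\Omega^1_P\otimes R$ the module of conormal forms, and by $\mathcal D\subset\mathcal C$ the submodule generated by the $df$ with $f\in I$.
\end{definition}

At a smooth point of $X$, the sheaves $I/I^2$, $\mathcal D$ and $\mathcal C$ all coincide with the conormal bundle. The second part of the next proposition rests on the classical description of the normal module in codimension two, whose proof we include.

\begin{proposition}
\label{P::conormal}
Let $X\subset(\CM^m,0)$ be a normal germ.
\begin{enumerate}
\item If $X$ is a complete intersection, or is Gorenstein of codimension three, then $\mathcal C=\mathcal D$.
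\item If $X$ is Cohen--Macaulay of codimension two, there is a non-zero ideal $\kk\subset R$ such that $\kk\,\mathcal C=\kk\,\mathcal D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $X$ is normal, a map from a finite reflexive module to a finite torsion-free module is bijective as soon as it is bijective on the smooth part of $X$.

In case (1), the module $I/I^2$ is free or, by a theorem of Herzog \cite{Herz}, maximal Cohen--Macaulay. It is therefore reflexive, and $d:I/I^2\to\mathcal C$ is bijective.

In case (2), put $K=\Ext^1_P(I,P)=\Ext^2_P(R,P)$. This is the canonical module of $R$. It is torsion-free of rank one, hence isomorphic to a non-zero ideal $\kk\subset R$. The ideal $I$ has a free resolution of length one, so the functor $\Ext^1_P(I,-)$ is isomorphic to $K\otimes_P-$. The sequence $0\to I\to P\to R\to0$ thus gives an exact sequence
$$\Hom_P(I,P)\longrightarrow\Hom_P(I,R)\longrightarrow K\otimes_PI\longrightarrow K .$$
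As $I$ has height two, every homomorphism $I\to P$ is the multiplication by an element of $P$. Hence the first arrow is zero. The last one is zero because $IK=0$. Consequently
$$\kk\otimes_RI/I^2\simeq\Hom_R(I/I^2,R),$$
and this module, being a dual, is reflexive. The map
$$\kk\otimes_RI/I^2\longrightarrow\kk\,\mathcal C,\qquad a\otimes f\mapsto a\,df$$
is bijective on the smooth part of $X$, hence bijective. Its image is $\kk\,\mathcal D$.
\end{proof}

\section{Normal Lagrangian germs}

\subsection{Hamiltonian fields and smooth factors}
For a one-form $\alpha$, let $X_\alpha$ be the vector field defined by $\iota_{X_\alpha}\omega=\alpha$, and write $X_f=X_{df}$. At a smooth point of a Lagrangian germ $L$, the tangent space is its own symplectic orthogonal. Therefore
$$\alpha\text{ is conormal to }L\iff X_\alpha\text{ is tangent to }L .$$
In particular, the Hamiltonian fields of the equations of $L$ are tangent to $L$. This has the following well-known consequence (\cite{Gi,SvS1}).

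\begin{proposition}
\label{P::product}
Let $L\subset(\CM^{2n},0)$ be a Lagrangian germ of embedding dimension at most $2n-s$. Then $L$ is symplectomorphic to $L'\times\CM^s$, where $L'\subset(\CM^{2n-2s},0)$ is Lagrangian and $\CM^s\subset\CM^{2s}$ is a Lagrangian subspace.
\end{proposition}
\begin{proof}
If $s>0$, some equation $f$ of $L$ has a non-zero differential at the origin. Choose Darboux coordinates with $p_1=f$. Then $L$ lies in $\{p_1=0\}$ and is invariant under the flow of $\partial_{q_1}$. It is thus the product of a Lagrangian germ with the $q_1$-axis, and we conclude by induction on $s$.
\end{proof}

\subsection{The action form}
\begin{proposition}
\label{P::action}
If $L$ is a normal Lagrangian germ, there is a one-form $\alpha$ conormal to $L$ with $d\alpha=\omega$. The field $\xi=X_\alpha$ is then tangent to $L$ and satisfies $\Lie_\xi\omega=\omega$.
\end{proposition}
\begin{proof}
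Let $\lambda$ be a primitive of $\omega$, and let $\pi:\tilde L\to L$ be a resolution for which $\pi^{-1}(0)$ is a normal crossing divisor. The form $\pi^*\lambda$ is closed. Its integral over any piecewise smooth loop in $\pi^{-1}(0)$ is zero, since $\pi$ maps the loop to a point. Hence it is exact on a neighbourhood which retracts by deformation onto $\pi^{-1}(0)$. As $L$ is normal, a primitive is the pull-back of a holomorphic function on $L$, which we extend to a function $h$ on $(\CM^{2n},0)$. Take $\alpha=\lambda-dh$.
\end{proof}

For complete intersections, the next theorem is known, as recalled in the introduction. The last step of the proof is the Lagrangian form of an observation of Zhitomirskii (\cite{Zh}; see also \cite{Hw}).

\begin{theorem}
\label{T::Gorenstein}
Let $L$ be a normal Lagrangian germ. If $L$ is a complete intersection, or is Gorenstein of dimension at most three, then it is smooth.
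\end{theorem}
\begin{proof}
A Gorenstein germ of codimension at most two is a complete intersection, so Proposition \ref{P::conormal}(1) applies in all cases. Let $f_1,\dots,f_r$ generate the ideal of $L$. The form of Proposition \ref{P::action} can be written $\alpha=\sum a_i\,df_i+\sum f_i\beta_i$. At the origin we get
$$\omega=\sum_i df_i\wedge(\beta_i-da_i).$$
The Zariski tangent space of $L$ is therefore isotropic. Its dimension is at most $n$, so $L$ is smooth.
\end{proof}

\subsection{Transversal slices}
The following statement will allow us to apply Proposition \ref{P::product} along the singular locus.

\begin{proposition}
\label{P::slice}
Let $L$ be a Lagrangian variety of dimension $n$ with rational singularities, and let $S$ be an irreducible component of its singular locus, of dimension $s$. There are a point $o\in S$ and Darboux coordinates $(q,p,z)\in\CM^s\times\CM^s\times\CM^{2n-2s}$ centred at $o$ such that
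\begin{enumerate}
\item $q_1,\dots,q_s$ is a regular sequence on $L$, and the slice $L_0=L\cap\{q=0\}$ has an isolated rational singularity at $o$,
\item the functions $p_1,\dots,p_s$ are integral over $\m^2\subset\OM_{L_0,o}$.
\end{enumerate}
In particular, if this ideal is integrally closed, the embedding dimension of $L$ at $o$ is at most $2n-s$.
\end{proposition}
\begin{proof}
Restricting to a small open set, we may suppose that $S$ is smooth and is the whole singular locus. Choose a resolution $\pi:\tilde L\to L$ which is an isomorphism over $L\setminus S$ and on which the ideal $I_S$ of $S$ defines a divisor with simple normal crossing support $B$. We have $\pi^*\omega=0$, and some component of $B$ maps onto $S$. Hence $S$ is isotropic, and there are Darboux coordinates in which
$$S=\{p=0,\ z=0\},\qquad\omega=\sum_{i=1}^s dq_i\wedge dp_i+\omega',$$
where $\omega'$ is a constant form in the variables $z$.

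By Sard's theorem, there is a point $o\in S$ such that $q(o)$ is a regular value of $q\circ\pi$ on $\tilde L$ and on every intersection of components of $B$. We translate $q$ so that $q(o)=0$.

The space $L_0\setminus\{o\}$ is then smooth of dimension $n-s$. As $L$ is Cohen--Macaulay, $q$ is a regular sequence on it. The submanifold $\tilde L_0=\{q=0\}$ of $\tilde L$ is transverse to $B$. Tensoring the equality $R\pi_*\OM_{\tilde L}=\OM_L$ with the Koszul complex of $q$, we obtain $R\pi_*\OM_{\tilde L_0}=\OM_{L_0}$. Thus $L_0$ is normal, $\tilde L_0$ is a resolution of it, and its singularity is rational. This proves (1).

Near a point of $\pi^{-1}(o)$, choose coordinates $(q,t_1,\dots,t_{n-s})$ on $\tilde L$ in which $I_S\OM_{\tilde L}$ is generated by a monomial $\tau=t_1^{m_1}\cdots t_k^{m_k}$, with all $m_j>0$. The components of $p$ and $z$ are divisible by $\tau$, and the fields $\partial_{q_i}$ and $t_j\partial_{t_j}$ preserve the ideal $(\tau)$. Evaluating $\pi^*\omega=0$ on these two fields gives
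$$t_j\partial_{t_j}p_i=-\omega'(\partial_{q_i}z,\ t_j\partial_{t_j}z)\in(\tau^2).$$
For $j\leq k$, the function $p_i$ vanishes on $\{t_j=0\}$, so it is divisible by $t_j^{2m_j}$. Hence $p_i\in(\tau^2)$. Restricting to $\tilde L_0$, we see that $p_i$ is a section of $\m^2\OM_{\tilde L_0}$, which proves (2).

If $\m^2$ is integrally closed, it contains the $p_i$. By Nakayama's lemma, the maximal ideal of $\OM_{L,o}$ is then generated by the $2n-s$ functions $q,z$.
\end{proof}

\subsection{Statement of the main theorem}

\begin{theorem}
\label{T::main}
Let $L\subset(\CM^4,0)$ be a normal singular surface germ which is Lagrangian for a symplectic form $\omega$. There is a germ of biholomorphism $\varphi$ of $(\CM^4,0)$ such that $\varphi(C)=L$ and $\varphi^*\omega=\omega_C$.
\end{theorem}

\begin{example}
A surface germ is normal if and only if it is Cohen--Macaulay and its singularity is isolated. Neither condition can be dropped. For coprime integers $0<a<b$, the image of
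$$(s,t)\mapsto(s^{a+b},s^bt^a,s^at^b,t^{a+b})$$
is Lagrangian for $(b-a)\,dx_1\wedge dx_4-(a+b)\,dx_2\wedge dx_3$. It is the cone over a curve of type $(a,b)$ on the quadric $x_1x_4=x_2x_3$. Its singularity is isolated when $a=1$, and it is Cohen--Macaulay when $b=a+1$. These two infinite series have only $C$ in common.
\end{example}

\begin{corollary}
Let $L$ be a Lagrangian variety of dimension $n$ with rational singularities.
\begin{enumerate}
\item Outside a closed analytic subset of codimension at least three in $L$, the germ of $L$ at each singular point is symplectomorphic to $C\times\CM^{n-2}$.
\item If $L$ is Gorenstein, its singular locus has codimension at least four.
\end{enumerate}
\end{corollary}
\begin{proof}
The points where the embedding dimension of $L$ exceeds $n+2$ form a closed analytic subset $Y$ of the singular locus. By Propositions \ref{P::square} and \ref{P::slice}, $Y$ contains no component of that locus of dimension $n-2$. So its codimension is at least three. At a singular point outside $Y$, Proposition \ref{P::product} gives $L=L'\times\CM^{n-2}$, where $L'$ is a normal singular Lagrangian surface. Theorem \ref{T::main} now proves (1).

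Suppose that $L$ is Gorenstein. Since $C$ is not Gorenstein, the singular locus has no component of codimension two. Assume that it has a component of codimension three, and take the point $o$ and the slice $L_0$ of Proposition \ref{P::slice}. By Theorem \ref{T::Gorenstein}, the germ $(L,o)$ is not a complete intersection. Hence $L_0$ is an isolated rational Gorenstein threefold singularity which is not a complete intersection. Propositions \ref{P::square}, \ref{P::slice} and \ref{P::product} give $(L,o)=L'\times\CM^{n-3}$, where $L'$ is a normal singular Gorenstein Lagrangian threefold. This contradicts Theorem \ref{T::Gorenstein}.
\end{proof}

\begin{example}
The cone over the product of a line and a conic in $\PM(\CM^2\otimes\CM^3)$ and the cone over $\PM^1\times\PM^1\times\PM^1\subset\PM^7$ are Lagrangian (\cite{LM}). Both are isolated normal toric singularities, hence rational. The first has dimension three. The second has dimension four and is Gorenstein. The two bounds of the corollary are therefore sharp.
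\end{example}

\begin{remark}
Let $\Lambda$ be a singular Legendrian surface germ in a contact fivefold, for instance a germ of the Nash blow-up of a surface in $\CM^3$. Then $\Lambda\times\CM^*$ is Lagrangian in the symplectisation. If $\Lambda$ is a rational singularity, the corollary gives an isomorphism of germs $\Lambda\times\CM\simeq C\times\CM$. A slice transverse to the singular line of $C\times\CM$ is a graph over $C$, so $\Lambda$ is isomorphic to $C$. We do not know whether this remains true for normal Legendrian surfaces which are not rational. Their embedding dimension could be five, and Proposition \ref{P::conormal}(2) would then not apply.
\end{remark}

\section{Proof of the main theorem}

Let $I$ be the ideal of $L$. We have $I\subset\m^2$. Otherwise, by Proposition \ref{P::product}, $L$ would be the product of a normal curve with a line, hence smooth.

Denote by $\hat P$, $\hat I$ and $\hat R$ the completions of $\OM_{\CM^4,0}$, $I$ and $\OM_{L,0}$. The ring $\hat R$ is a normal domain. Its module $\Theta$ of $\CM$-derivations has rank two, and is the completion of the module of vector fields on $L$.

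The germ $L$ is Cohen--Macaulay of codimension two. The map $\alpha\mapsto X_\alpha$ identifies $\mathcal C$ with the module of vector fields on $L$, and $\mathcal D$ with the submodule generated by the $X_f$, $f\in I$. Let $\delta\in\Theta$ and $g\in\hat R$, and let $J_g$ be the ideal generated by the $X_f(g)$, $f\in I$. Proposition \ref{P::conormal}(2) gives $\delta(g)\,\kk\hat R\subset J_g\,\kk\hat R$. Thus $\delta(g)$ is integral over $J_g$, and along every arc $\hat R\to\CM[[t]]$ we have
\begin{equation}
\label{E::order}
\ord\delta(g)\ \geq\ \min_{f\in I}\ \ord X_f(g).
\end{equation}
We shall use this inequality to produce two commuting symmetries of $L$.

Recall the Jordan decomposition of a formal vector field $\delta$ vanishing at the origin (see e.g.\ \cite{Sa}). The semisimple parts of its actions on the spaces $\hat P/\m^k$ define a vector field $\delta_s$, which is linear and diagonal in suitable formal coordinates. The field $\delta_s$ preserves every ideal preserved by $\delta$, and it commutes with every field which vanishes at the origin and commutes with $\delta$. On jets of differential forms, $\Lie_{\delta_s}$ is the semisimple part of $\Lie_\delta$. So $\Lie_\delta\omega=c\,\omega$ implies $\Lie_{\delta_s}\omega=c\,\omega$ for any constant $c$.

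The field $\xi$ of Proposition \ref{P::action} vanishes at the origin, since its flow preserves the singular point. Its semisimple part
$$E=\sum_{i=1}^4w_ix_i\partial_{x_i},\qquad w_i\in\CM,$$
preserves $\hat I$ and satisfies $\Lie_E\omega=\omega$. In particular, the weights $w_i$ are not all zero. Each homogeneous component of an element of $\hat I$ belongs to $\hat I+\m^k$ for all $k$, hence to $\hat I$.

\begin{lemma}
There is an element $f\in\hat I$ such that $X_f$ commutes with $E$ and the linear part of $X_f$ is not nilpotent.
\end{lemma}
\begin{proof}
For $f\in\hat I$, the field $X_f$ preserves $\hat I$ and vanishes at the origin. Let $A_f$ be the endomorphism that it induces on $V=\m/\m^2$. If $f$ is homogeneous of weight $c$, applying $\Lie_E$ to $\iota_{X_f}\omega=df$ gives
$$[E,X_f]=(c-1)X_f .$$
So $A_f$ shifts the weights by $c-1$, and is nilpotent if $c\neq1$.

Suppose that the lemma is false. Then $A_f$ is nilpotent for every homogeneous $f\in\hat I$. These endomorphisms form a set closed under commutators, and their linear span contains all the $A_f$. By Jacobson's form of Engel's theorem (\cite{Ja}, Chapter II), a set of nilpotent endomorphisms closed under commutators generates a nilpotent associative algebra $\mathcal A$. The filtration $V\supset\mathcal AV\supset\mathcal A^2V\supset\cdots$ is stable under $E$. We may therefore choose the homogeneous coordinates $x_i$ so that
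\begin{equation}
\label{E::flag}
X_f(x_i)\in(x_{i+1},\dots,x_4)+\m^2\qquad\text{for all }f\in\hat I\text{ and all }i .
\end{equation}

Let $J\subset\hat R$ be the ideal generated by the coordinates of weight zero. We claim that $J$ is $\m$-primary. If not, there is a non-constant arc along which all these coordinates vanish. Along this arc, let $i$ be the largest index such that $\ord x_i=\ord\m$. Then $w_i\neq0$, and \eqref{E::flag} gives
$$\ord E(x_i)=\ord\m<\ord X_f(x_i)\qquad\text{for all }f\in I .$$
This contradicts \eqref{E::order}, and the claim follows.

The domain $\hat R$ is thus finite over the image of the ring of power series in the coordinates of weight zero. The derivation $E$ kills this subring. In characteristic zero, it must then kill $\hat R$. Hence $x_i\in\hat I$ whenever $w_i\neq0$, which is impossible since $\hat I\subset\m^2$.
\end{proof}

\begin{lemma}
In suitable formal coordinates, $\hat I$ is the ideal of the cone $C$.
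\end{lemma}
\begin{proof}
Let $D$ be the semisimple part of the field $X_f$ just found. It is non-zero, commutes with $E$, preserves $\hat I$, and satisfies $\Lie_D\omega=0$. Choose coordinates $x_i$ which are eigenfunctions of both $E$ and $D$, and let $v_i\in\CM^2$ be the corresponding pairs of eigenvalues. From now on, weights are such pairs. The ideal $\hat I$ contains the homogeneous components of its elements.

The form $\omega$ has weight $(1,0)$. Since its Pfaffian at the origin has a non-zero term, we obtain:
\begin{equation}
\label{E::pairs}
\text{the four weights $v_i$ split into two pairs, each with sum $(1,0)$.}
\end{equation}
As $D\neq0$, it follows that the $v_i$ span $\CM^2$. The free abelian group $M\subset\CM^2$ which they generate has therefore rank $r\geq2$.

Each homomorphism $\ell:M\to\CM$ defines a derivation $D_\ell=\sum\ell(v_i)x_i\partial_{x_i}$ of $\hat R$. Choose $r$ weights $v_{i_1},\dots,v_{i_r}$ independent over $\ZM$, and homomorphisms $\ell_1,\dots,\ell_r$ dual to them. The matrix $(D_{\ell_j}x_{i_k})$ is diagonal, and its diagonal entries are non-zero in $\hat R$. So the $D_{\ell_j}$ are independent over $\hat R$. Hence $r=2$, and these derivations span $\Theta$ over the fraction field of $\hat R$.

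An element of this field which is killed by $\Theta$ is constant. Indeed, the coefficients of its minimal polynomial over a Noether normalisation $\CM[[u,u']]$ are killed by $\partial_u$ and $\partial_{u'}$. Consequently, \emph{two Laurent monomials of the same weight are proportional in the fraction field of $\hat R$.}

Let $\Gamma\subset M$ be the semigroup generated by the $v_i$. It has the following properties.
\begin{enumerate}
\item No non-empty sum of the $v_i$ is zero. Otherwise a monomial in $\m$ would be a non-zero constant in $\hat R$.
\item The $v_i$ are distinct, and none is a sum of two or more of them. This holds because $\hat I\subset\m^2$.
\item If $v\in M$ and $kv\in\Gamma$ for some $k>0$, then $v\in\Gamma$. To see this, take a Laurent monomial $\mu$ of weight $v$. Its $k$-th power is proportional to a monomial, so $\mu\in\hat R$ by normality. Being a non-zero element of weight $v$, it is represented by a non-zero series of monomials of weight $v$.
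\end{enumerate}
Thus $\Gamma$ is the set of lattice points of a strictly convex plane cone, and the four $v_i$ are its minimal generators. Number them in the order in which they occur in the cone. By the Hirzebruch--Jung description of such semigroups (\cite{Fu}, Section 2.6), $v_2,v_3$ is a basis of $M$ and
$$v_1=a\,v_2-v_3,\qquad v_4=b\,v_3-v_2,\qquad a,b\geq2 .$$
The equalities $v_1+v_2=v_3+v_4$ and $v_1+v_3=v_2+v_4$ would give $a=-2$ and $a=0$ respectively. By \eqref{E::pairs}, we must have $v_1+v_4=v_2+v_3$, that is, $a=b=2$.

After rescaling $x_1$ and $x_4$, the relations $x_1x_3=x_2^2$ and $x_2x_4=x_3^2$ hold in $\hat R$. Since $\hat R$ is a domain, they imply $x_1x_4=x_2x_3$. So $\hat I$ contains the completed ideal of $C$. Both ideals are prime of height two, hence they are equal.
\end{proof}

Formally isomorphic analytic germs are isomorphic, by Artin's approximation theorem \cite{Ar}. An isomorphism between two germs in $(\CM^4,0)$ extends to the ambient space. We may therefore suppose that $L=C$. It remains to normalise the symplectic form, which we do by Moser's method (see also \cite{Gi}).

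Write $\omega=\sum_{k\geq2}\omega_k$, where $\omega_k$ has degree $k$ for the homotheties. The form $\omega_2$ is constant and non-degenerate. Since $C$ is a cone, each $\omega_k$ vanishes on it. Let $e$ be the radial vector field, which is tangent to $C$. The holomorphic form
$$\beta=\sum_{k\geq3}\frac1k\,\iota_e\omega_k$$
is conormal to $C$, vanishes at the origin, and satisfies $d\beta=\omega-\omega_2$. For $t\in[0,1]$, the form $\sigma_t=\omega_2+t\,d\beta$ is symplectic near the origin, and $C$ is Lagrangian for it. The field $Y_t$ defined by $\iota_{Y_t}\sigma_t=-\beta$ is thus tangent to $C$ and vanishes at the origin. Its flow at time one preserves $C$ and pulls $\omega$ back to $\omega_2$.

Finally, the parametrisation of $C$ pulls $dx_i\wedge dx_j$ back to
$$3(j-i)\,s^{7-i-j}\,t^{i+j-3}\,ds\wedge dt .$$
Hence the constant two-forms which vanish on $C$ are the multiples of $\omega_C$. A homothety transforms $\omega_2$ into $\omega_C$, and Theorem \ref{T::main} follows. \qed

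\end{document}
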